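# The global Gross–Prasad conjecture for special orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that non-vanishing of the central Rankin–Selberg $L$-value implies non-vanishing of the Gross–Prasad period, for special orthogonal groups of every rank and corank over every number field. With the opposite implication, due to Jiang and Zhang, this proves the global Gan–Gross–Prasad conjecture for orthogonal groups.

## 1. Introduction

Let $F$ be a number field. Let $V,W$ be quadratic spaces of dimensions $2n+1$ and $2m$, with $n,m\ge1$. The pair is *relevant* if, after scaling both forms, $V$ is Witt equivalent to $W\oplus\langle-1\rangle$. We always scale in this way. The *Bessel period* $\mathcal P$ of two automorphic forms is the integral, over the smaller group, of one form against the Bessel coefficient of the other. In codimension one it is the integral of their product.

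A *generic parameter* for $\mathrm{SO}(V)$ is an isobaric sum $\Pi$ on $\mathrm{GL}_{2n}$ of distinct cuspidal representations of symplectic type. For $\mathrm{SO}(W)$ it is a sum $\tau=\boxplus\tau_i$ on $\mathrm{GL}_{2m}$ of distinct cuspidal representations of orthogonal type, whose central character $\omega$ is the discriminant character of $W$. Let $S$ be the set of places that are archimedean, dyadic, or ramified for $F$, $\Pi$ or $\tau$.

**Theorem A.** *Let $\pi,\sigma$ be irreducible cuspidal representations of $\mathrm{SO}(V)$, $\mathrm{SO}(W)$ with generic parameters $\Pi,\tau$. Suppose that every $\pi_v\otimes\sigma_v$ has a non-zero Bessel functional and that $L^S(\frac12,\Pi\times\tau)\neq0$. Then $\mathcal P(\pi,\sigma')\ne0$ for some cuspidal realization $\sigma'$ of $\sigma$.*

**Theorem B.** *If $L^S(\frac12,\Pi\times\tau)\ne0$, there are a relevant pair $(V,W)$ and cuspidal $\pi,\sigma$ with parameters $\Pi,\tau$ such that $\mathcal P(\pi,\sigma)\neq0$.*

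Jiang and Zhang [JZ] proved that $\mathcal P(\pi,\sigma)\ne0$ implies $L(\frac12,\Pi\times\tau)\neq0$. If $\Pi$ or $\tau$ is tempered at the places in $S$, the omitted local factors are finite at $\frac12$. We therefore obtain the conjecture of Gross and Prasad [GP], in the form [GGP, Conjecture 24.1].

**Corollary C.** *Let $\pi\otimes\sigma$ be tempered, cuspidal and of multiplicity one. Then $\mathcal P(\pi,\sigma)\neq0$ if and only if all the local Bessel functionals exist and $L(\frac12,\Pi\times\tau)\ne0$.*

**Previous results.** The implication proved here was known in low rank and in special families:

- $\mathrm{SO}_3\times\mathrm{SO}_2$ (Waldspurger) and $\mathrm{SO}_4\times \mathrm{SO}_3$ (Harris–Kudla, Ichino);
- endoscopic cases of $\mathrm{SO}_5\times\mathrm{SO}_4$ (Gan–Ichino);
- cases in which one group is $\mathrm{SO}_2$ (Furusawa–Morimoto, Jiang–Zhang).

In general, [JZ] derive it from an unproved conjecture on Fourier coefficients of residual representations. Recently Chen and Wang [CW] proved part of an unramified geometric analogue. Mao and Wan [MaW] proposed a comparison of relative trace formulas and proved its fundamental lemma, leaving the transfer and the spectral comparison open.

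**Scope.** We do not prove the refined formula of Ichino and Ikeda. For non-tempered parameters we do not treat the possibility, excluded by the Ramanujan conjecture, that a local factor in $S$ has a pole at $\frac12$. We use the endoscopic classification, and so inherit its dependence on the twisted weighted fundamental lemma.

**Method.** We attach to $\sigma$ a family of kernel functions that behave like theta kernels. They lift $\bar\sigma$ to a Siegel Eisenstein series, whose period against the generic form $\pi_0$ with parameter $\Pi$ is the central value. A see-saw identity then shows that $\pi_0$ has a non-zero lift $\pi'$. The lift of $\pi'$ back contains a generic form, and its Whittaker coefficient unfolds to the period of $\pi'$ and $\sigma$.

Kernels of this kind were introduced by Ginzburg [Gi]; see also [J]. We deform Fourier coefficients as in [GGS, GGKPS]. Section 6 is modelled on the see-saw, Rallis's tower property and Kudla's filtration for the classical theta correspondence.

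## 2. Conventions and quoted results

Write $\mathbb A$ for the adeles, $\psi$ for the standard additive character, $\nu=|\det|$, $[G]=G(F)\backslash G(\mathbb A)$, and $\mathbb H$ for the hyperbolic plane. Conjugation by a rational element of $\mathrm O\smallsetminus\mathrm{SO}$ is denoted $\theta$. It does not affect the vanishing of Bessel periods.

For unitary $\varrho$, let $\mathrm{Eis}(\varrho)$ be the space of values at $0$ of the Eisenstein series induced from $\varrho$. A function has *no logarithms* if the split centre of each Levi subgroup acts semisimply on the corresponding constant term. Representations are smooth. When we say that a space contains, or is a sum of, irreducible representations, we refer to its $K$-finite vectors. This is harmless because all our periods are continuous.

**(C1) Classification** [A, AG, CZ, Is]. Every discrete representation of a special orthogonal group has an Arthur parameter $\boxplus\varrho_i[b_i]$, multiplicity free with the $\varrho_i$ self-dual, which gives its Satake parameters almost everywhere. For a generic parameter, the local components lie in the Vogan packets, whose members are labelled by characters of component groups. A member of the global packet is automorphic exactly when the product of its labels is trivial on the global component group. Its multiplicity is then one for $\mathrm{SO}(V)$ and for $\mathrm O(W)$. Twisting by $\det$ changes labels only on odd-dimensional summands.

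We also use the Jacquet–Shalika theorems: isobaric sums are determined by their Satake parameters, and the local exponents of a unitary cuspidal representation of $\mathrm{GL}_N$ lie in $(-\frac12,\frac12)$.

**(C2)** [A, AG]. If $\delta_v$ is an irreducible generic unitary representation of $\mathrm{GL}_N(F_v)$, its induction to split $\mathrm{SO}_{2N}$ is a direct sum of members of the packet of $\delta_v\oplus\delta_v^\vee$. No two summands are isomorphic or $\theta$-conjugate.

**(L) The local conjecture** [W, MW2, Lu, CL, Ch]. The relevant Vogan packet of generic local parameters $\Pi_v,\tau_v$ contains exactly one member with a Bessel functional, up to $\theta$. The label of its even orthogonal factor is
$$\chi_{\Pi_v}(z)=\varepsilon(\tfrac12,\tau_v^z\otimes\Pi_v)\,\det(\tau_v^z)(-1)^{\dim\Pi_v/2},$$
where $\tau_v^z$ is the $(-1)$-eigenspace of $z$. The Whittaker datum normalizing this label depends only on the Witt class of the odd space.

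**(G)** [GRS]. Split $\mathrm{SO}_{2n+1}$ has a globally generic cuspidal representation $\pi_0$ with parameter $\Pi$.

**(Z1)** [GPR; JZ, §§4–5 and Appendix A]. Let $\rho$ be cuspidal on $\mathrm{GL}_d$, with $2m+2d>2n+1$. Let $Z(s)$ be the Bessel period of a cuspidal $\pi$ against the Eisenstein series induced from $\rho\nu^s\otimes\sigma$. If $\mathcal P(\pi,\sigma)=0$, then $Z(s)\equiv0$. If $n=m$ and $\mathcal P(\pi,\sigma)\ne0$, then $Z(s)\not\equiv0$ for some data.

**(Z2)** [So; GRS, Chapter 3]. Let $\delta$ be an isobaric sum on $\mathrm{GL}_N$, $N>n$, of distinct unitary cuspidal representations unramified outside $S$. The Bessel period of $\pi_0$ against the Eisenstein series on split $\mathrm{SO}_{2N}$ induced from $\delta\nu^s$ equals
$$Z_S(s)\,L^S(s+\tfrac12,\Pi\times\delta)\big/L^S(2s+1,\delta,\Lambda^2)$$
for data unramified outside $S$. Here $Z_S$ is meromorphic, and the data can be chosen so that it has no zero at a given point.

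## 3. Three lemmas on automorphic forms

**Lemma 3.1.** *Let $\varrho$ be a unitary cuspidal representation of a Levi subgroup. An automorphic form with no logarithms, all of whose cuspidal components are associate to $\varrho$, lies in $\mathrm{Eis}(\varrho)$.*

*Proof.* By Franke's theorem [Fr], the form is a combination of derivatives at $0$, of order at most $j$, of Eisenstein series induced from $\varrho$. These series are holomorphic at $0$. Take $j$ minimal, and let $u\in\mathrm{Ind}\,\varrho\otimes\mathrm{Sym}^j\mathfrak a^*$ be the top-order part. The degree $j$ part of the $\varrho$-component of the constant term is $\sum w u$, summed over the stabilizer of $\varrho$ in the Weyl group. If $j>0$, this sum vanishes. By the functional equations, $u$ and $wu$ give the same form modulo derivatives of lower order. Averaging contradicts minimality. ∎

**Lemma 3.2.** *Let $\mathcal T$ be a space of smooth functions of uniform moderate growth on $[G]$, stable under right translation and convolution. Suppose that for almost all $v$ its irreducible spherical $G(F_v)$-subquotients have Satake parameter $\Lambda_v$.*

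*(a) If $G$ is odd orthogonal and $\Lambda$ is a generic parameter, then $\mathcal T$ is a sum of cuspidal representations with parameter $\Lambda$.*

*(b) Let $G$ be split even orthogonal and $\Lambda=\delta\boxplus\delta^\vee$. Here $\delta=\tau\boxplus\rho$, with $\rho$ unitary cuspidal, of even degree and not self-dual. If $\mathcal T$ has no logarithms, then $\mathcal T\subset \mathrm{Eis}_X(\delta)+\mathrm{Eis}_{\theta X}(\delta)$, where the subscript is the Lagrangian stabilized by the inducing parabolic.*

*Proof.* Let $\xi\in\mathcal T$ be $K$-finite. Pair a constant term of a translate of $\xi$ with a cusp form on the Levi subgroup. This gives a function $c$ on the connected split centre $\mathbb R^j$.

For almost all $v$, the cyclic spherical Hecke module generated by $\xi$ has finite support, so it is finite dimensional. The Hecke algebra acts on $c$ through a finite homomorphism to the group algebra of a lattice $(\log q_v)L$. So $c$ is finite under translation by this lattice. Two places of different residue characteristic give a dense subgroup, so $c$ is an exponential polynomial.

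Each exponent gives a cuspidal datum with Satake parameters $\Lambda_v$. By (C1), $\Lambda=\varrho\boxplus\Psi\boxplus\varrho^\vee$, where $\varrho$ is the general linear part of the datum and $\Psi$ is a generic parameter. In (a) this forces $\varrho=0$. In (b) it forces $\Psi=0$, and $\varrho=\tau\boxplus\rho$ or $\tau\boxplus\rho^\vee$.

Only finitely many such data occur with a given level and given $K$-types. A function whose cuspidal components all vanish is zero, so $\xi$ is an automorphic form. Now (a) follows, and (b) follows from Lemma 3.1. ∎

The next lemma uses a Poincaré series argument of the kind in [SV, §16].

**Lemma 3.3.** *Let $\sigma$ be cuspidal on $H=\mathrm{SO}(W)$ with generic parameter. Then $G=\mathrm{SO}(W\oplus\langle-1\rangle)$ has a cuspidal representation $\pi^\flat$ with generic parameter and $\mathcal P(\pi^\flat,\sigma)\neq0$.*

*Proof.* Choose three places $v_0,v_1,v_2$ of large residue characteristic at which $H$ is split. We may assume that $\sigma$ is spherical there, and generic for the unramified Whittaker datum.

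At $v_0$, take a cuspidal Deligne–Lusztig representation $R$ of $G(\mathbb F_q)$ attached to the torus of order $q^m+1$. A non-identity element of this torus fixes exactly one line pointwise, and that line has non-split complement. So the element is not conjugate into $H$. The Steinberg character vanishes off the semisimple elements. Hence only the identity contributes to $\langle R|_H,\mathrm{St}_H\rangle$, which is therefore positive.

Let $\Phi_{v_0}$ be the inflated character of $R$. It is of positive type, and acts by zero on non-supercuspidal representations. The generic representation $\sigma_{v_0}$ contains $\mathrm{St}_H$ [CS]. (Generic characters of conductors $\mathcal O$ and $\mathfrak p$ are conjugate in $\mathrm{SO}_{2m}$.)

We can thus choose $\xi=\otimes\xi_v\in\sigma$, spherical at $v_1,v_2$, and test functions $\Phi_v$ of positive type for $v\ne v_1,v_2$, with $\int_{H(F_v)}\Phi_v(h)\langle h\xi_v,\xi_v\rangle dh>0$. Let $\Phi_{v_1}$ be spherical. Let $\Phi_{v_2}=1_{K_i}/\mathrm{vol}(K_i\cap H)$, for compact open subgroups $K_i$ shrinking to $1$. Put
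$$I_i=\iint_{[H]^2}\sum_{\gamma\in G(F)}\Phi(h^{-1}\gamma h')\,\xi(h)\overline{\xi(h')}\,dh\,dh'.$$
Spectrally, $I_i=\int\widehat\Phi_{v_1}\,d\mu_i$. Here $\mu_i$ is a positive measure on the spherical unitary dual, carried by the $\pi_{v_1}$ with $\pi$ cuspidal and $\mathcal P(\pi,\sigma)\neq0$.

Let $e$ be the vector fixed by $H$, and $\Omega_i=\operatorname{supp}(\Phi)e$. The terms with $\gamma\notin H(F)$ are bounded by a constant times
$$\int_{[H]}|\xi(h)|\ \#\{x\in G(F)e:\ x\neq e,\ h^{-1}x\in\Omega_i\}\,dh .$$
The count has moderate growth, and for each $h$ it decreases to $0$. So $I_i$ tends to the contribution of $H(F)$. This is $C\int_{H(F_{v_1})}\Phi_{v_1}\phi_\sigma$, where $C>0$ and $\phi_\sigma$ is the zonal spherical function of $\bar\sigma_{v_1}$.

On the torus of $H$, the ratio of the half-moduli of $G$ and $H$ is $\prod|t_j|^{1/2}$. The exponents of $\sigma_{v_1}$ are less than $\frac12$, so $\Xi_G|\phi_\sigma|$ is integrable over $H(F_{v_1})$. By spherical inversion, the limit is at most a constant times the supremum of $|\widehat\Phi_{v_1}|$ on the tempered dual.

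Suppose that every contributing $\pi$ has a non-generic parameter. Then all the $\mu_i$ live on the closed set where some exponent is at least $\frac12$. By Stone–Weierstrass, we can take $\widehat\Phi_{v_1}\ge1$ on that set and arbitrarily small on the tempered dual. This contradicts the convergence of the total mass of $\mu_i$ to $C>0$. ∎

## 4. Small representations

Let $U$ be a quadratic space and $\mathfrak g=\mathfrak{so}(U)$. Identify $\mathfrak g$ with its dual by $y(X)=\frac12\operatorname{tr}(yX)$. A *pair* $(\mathfrak r,\varphi)$ consists of the Lie algebra of a unipotent subgroup $R$ and an element $\varphi\in\mathfrak g$ vanishing on $[\mathfrak r,\mathfrak r]$. It defines the character $\psi_\varphi=\psi\circ\varphi\circ\log$ of $R$.

**Definition.** A smooth representation $E$ of a $p$-adic group $\mathrm{SO}(U)$ is *$k$-small* if, whenever the coinvariants $E_{R,\psi_\varphi}$ are non-zero, there is $y\in\mathfrak g$ with $y^k=0$ and $y|_{\mathfrak r}=\varphi|_{\mathfrak r}$. A space of automorphic forms is $k$-small if it is so at one finite place.

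By exactness, smallness passes to subquotients, extensions and sums.

Let $\mathcal D_pE$ be obtained by taking the normalized Jacquet module (globally, the constant term) along an isotropic $p$-plane, and then the Whittaker functional on $\mathrm{GL}_p$.

### String representations

Work at an odd finite place. Let $\dim U=N$ be even, with $U$ unramified of discriminant character $\omega$. If $\omega\neq1$, let $\Theta(r_1,r_2)$ be the spherical representation of $\mathrm{SO}_{2r_1+2r_2+2}$ attached to the character
$$(\nu^{-r_1},\dots,\nu^{-1},\ \omega\nu^{-r_2},\dots,\omega\nu^{-1}).$$
This character is regular. By the Gindikin–Karpelevich formula, the exponents of $\Theta(r_1,r_2)$ are the shuffles of the two displayed sequences.

Write $\langle\beta;c\rangle$ for the unramified character of $\mathrm{GL}_c$ with exponent $(\beta,\beta\nu,\dots,\beta\nu^{c-1})$. We allow $c=0$. For even $k$, consider the induced representation
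$$\prod_{i=1}^{k/2}\langle\beta_i;c_i\rangle\rtimes1\quad(\omega=1),\qquad\qquad\prod_{i=1}^{k/2-1}\langle\beta_i;c_i\rangle\rtimes\Theta(r_1,r_2)\quad(\omega\ne1).$$
Its $k$ *bottoms* are the characters $\beta_i$ and $\beta_i^{-1}\nu^{1-c_i}$, together with $\nu^{-r_1},\omega\nu^{-r_2}$ when $\omega\neq1$. Relabel them $\beta_1,\dots,\beta_k$. Then
$$\beta_1\cdots\beta_k=\omega\,\nu^{-(N-k)/2}.\tag{4.1}$$
A *string representation* with these bottoms is a sum of finite length modules whose constituents occur, up to $\theta$, in such an induced representation.

**Lemma 4.1.** *Let $E$ be a string representation.*

*(i) Let $\varrho\otimes E'$ be a constituent of its Jacquet module along an isotropic $p$-plane, with $\varrho$ generic. Then the cuspidal support of $\varrho$ consists of $p$ of the bottoms. Moreover $E'$ is a string representation in which these $p$ bottoms are multiplied by $\nu$ and the others are unchanged.*

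*(ii) $E$ is $k$-small.*

*Proof.* (i) By the geometric lemma, $\varrho$ is a constituent of a product of characters $\langle\beta_i;p_i\rangle$, one for each bottom. Genericity forces all $p_i\le1$.

(ii) We first show that $\chi\circ\det\rtimes E'$ is $k$-small when $E'$ is $(k-2)$-small. Suppose its $(R,\psi_\varphi)$-coinvariants are non-zero. By Bruhat theory [BZ, §6], there is an isotropic subspace $L$, with stabilizer $P$, such that $E'_{R\cap P,\psi_\varphi}\neq0$. So on $\mathfrak r\cap\mathfrak p$, the functional $\varphi$ is the pull-back of some $y'\in\mathfrak{so}(L^\perp/L)$ with $y'^{k-2}=0$. Extend $\varphi|_{\mathfrak r}$ and $y'|_{\mathfrak p}$ to $y\in\mathfrak g$. Then $y$ preserves the flag $L\subset L^\perp\subset U$ and induces $0,y',0$. Hence $y^k=0$.

It remains to show that $\Theta(r_1,r_2)$ is $2$-small. After twisting by $\omega$ composed with the spinor norm, we may assume $r_1\ge r_2$. For a symplectic space $Y$, let $\Omega(U,Y)$ be the $\mathrm{Sp}(Y)$-coinvariants of the Weil representation of $U\otimes Y$. By the unramified theta correspondence [MVW, Chapter 5], $\Theta(r_1,r_2)$ is a quotient of $\Omega(U,Y)$ with $\dim Y=2r_2$. We show by induction on $\dim U$ that every $\Omega(U,Y)$ is $2$-small.

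Let $(\mathfrak r,\varphi)$ have non-zero coinvariants, with $R\ne1$. Then $R$ fixes an isotropic vector $x$. Let $N_x\cong U'=x^\perp/x$ be the unipotent radical of its stabilizer. Localize over the characters of $N_x$. We find $\zeta\in U'$ such that the coinvariants under $R_\zeta N_x$, for the character given by $\varphi$ and $\zeta$, are non-zero. It suffices to find $y$ for this new pair. Indeed, conjugating $y$ by $N_x$ changes $y|_{\mathfrak r}$ by an arbitrary element of $(\mathfrak r/\mathfrak r_\zeta)^*$.

In the mixed model, the Weil representation consists of Schwartz functions on $Y$ with values in the Weil representation of $U'\otimes Y$. At $w\in Y$, an element $u\in N_x$ acts by the Heisenberg operator $u\otimes w$. The point $w=0$ contributes $\Omega(U',Y)$, and only when $\zeta=0$.

For $w\neq0$, the $\zeta$-coinvariants of the fibre form the Weil representation of $U'\otimes Y'$, where $Y'=w^\perp/w$. The Heisenberg radical of the stabilizer of $w$ acts on it through $\zeta\otimes Y'$, with central character determined by $(\zeta,\zeta)$. So $\zeta$ is isotropic, and there are two cases.

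- If $\zeta=0$, the contribution is $\Omega(U',Y')$. Induction gives $y\in\mathfrak{so}(U')$.
- If $\zeta\neq0$, it is $\Omega(\zeta^\perp/\zeta,Y')$, and the unipotent radical of the stabilizer of $\zeta$ in $\mathrm{SO}(U')$ acts trivially. Take for $y$ the sum of the square-zero element $x^*\wedge\zeta$ defining the character of $N_x$ and the element of $\mathfrak{so}(\zeta^\perp/\zeta)$ given by induction. ∎

### A tower of automorphic representations

Let $\sigma$ be cuspidal on $\mathrm{SO}(W)$ with generic parameter $\tau$. Let $\rho=\rho_0\nu^{it}$, with $\rho_0$ unitary cuspidal on $\mathrm{GL}_d$, $d$ even, and $t\in\mathbb R$. Put
$$k=2m+2d,\qquad T=\tau\boxplus\rho\boxplus\rho^\vee,\qquad U_j=W\oplus\mathbb H^{d+kj}.$$

**Proposition 4.2.** *Fix $r\ge1$. For $t$ outside a countable set, there is an automorphic representation $E_r$ of $\mathrm{SO}(U_r)$ with the following properties, where $E_j=\mathcal D_k^{\,r-j}E_r$.*

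1. *At almost all $v$, $E_j$ is a string representation with bottoms $T_v\nu^{-j}$.*
2. *$E_r$ has no logarithms.*
3. *$E_0=\mathrm{Eis}(\rho\otimes\sigma)$.*
4. *If every $\tau_i$ has even degree, then the constant term of $E_r$ along the standard isotropic $(d+kr)$-plane lies in $\sigma$ as a function on $\mathrm{SO}(W)$.*

*Proof.* Consider the Eisenstein series induced from $\bigotimes_{j=r}^{1}\bigotimes_i\tau_i\nu^{\lambda_{ij}}\otimes\sigma$, near the dominant point $\lambda^0_{ij}=j$. Factor its intertwining operators into rank one operators. Those with argument $0$ are holomorphic. The others have argument at least $1$, so their local integrals converge.

By the Gindikin–Karpelevich formula, the only poles are simple poles along $\lambda_{i,j+1}-\lambda_{ij}=1$ and $\lambda_{i1}=1$. They come from the partial $L$-functions of $\tau_i\times\tau_i$ and $\tau_i\times\tau$. The corresponding roots form a basis, and $\lambda^0$ is a positive combination of them.

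Multiply the series by the equations of these hyperplanes and evaluate at $\lambda^0$. Each term of the constant term is separately holomorphic, so there are no logarithms. Only Weyl elements making all these roots negative survive, so the result is square integrable by Langlands' criterion [MW1]. The term with exponent $-\lambda^0$ is non-zero, being a non-zero constant times a product of convergent local intertwining integrals. Let $E^\circ$ be an irreducible summand on which this term is non-zero.

Let $\Delta$ be the Speh representation with cuspidal support $\rho\nu^{-r},\dots,\rho\nu^r$, and put $E_r=\mathrm{Eis}(\Delta\otimes E^\circ)$. Comparing Satake parameters gives (1) for $j=r$, and Lemma 4.1(i) gives it for all $j$.

The cuspidal components of $E_r$ are the images of those of $\Delta\otimes E^\circ$ under the operators $M(w)$, with $w$ positive on the inducing Levi subgroup. Every rank one factor of $M(w)$ depends non-trivially on $t$. So outside a countable set of $t$ it is holomorphic and invertible. This gives (2). A Weyl element that inverts only blocks of even size acts trivially on $W$, which gives (4).

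The representations $\tau_i\nu^{-j}$ and $\rho\nu^j$ in the cuspidal support, and their duals, are pairwise distinct. So exactly one Weyl element carries
$$(\rho\nu^{-r},\dots,\rho\nu^{r},\tau\nu^{-r},\dots,\tau\nu^{-1};\sigma)$$
to a datum with general linear part $(T\nu^{-r},\dots,T\nu^{-1},\rho)$. It is positive on the inducing Levi subgroup, and it inverts only blocks of size $d$.

Decompose the constant term of $E_r$ on $\mathrm{GL}_k^r\times\mathrm{SO}(U_0)$ by cuspidal support. The part with support $(T\nu^{-r},\dots,T\nu^{-1},\rho;\sigma)$ is thus non-zero. By Lemma 4.1(i), no other part has a Whittaker coefficient on $\mathrm{GL}_k^r$. By Lemma 3.1, this part lies in $T\nu^{-r}\otimes\dots\otimes T\nu^{-1}\otimes\mathrm{Eis}(\rho\otimes\sigma)$. That representation is irreducible outside a countable set of $t$, and $T$ is globally generic. This proves (3). ∎

## 5. Deforming Fourier coefficients

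In §§5–6, $E$ is either a smooth $p$-adic representation, or an automorphic representation, or the image of one under operators $\mathcal D_p$.

Let a subgroup $H$ normalize $\mathfrak r$ and fix $\varphi|_{\mathfrak r}$, and let $\delta_{\mathfrak r}$ be its modulus on $\mathfrak r$. Locally, $E[\mathfrak r,\varphi]$ denotes the $H$-module $\delta_{\mathfrak r}^{-1/2}E_{R,\psi_\varphi}$. Globally, it denotes the space of functions $\delta_{\mathfrak r}^{-1/2}e_{\mathfrak r,\varphi}$ on $H(\mathbb A)$, where
$$e_{\mathfrak r,\varphi}(h)=\int_{[R]}e(uh)\psi_\varphi(u)^{-1}du,\qquad e\in E.$$
Global Fourier series converge absolutely, with bounds of moderate growth. They may therefore be integrated termwise against rapidly decreasing functions.

Suppose $U=B\oplus C$ with $C$ split of odd dimension. Let $f\in\mathfrak{so}(C)$ be regular nilpotent with neutral element $h$. The *Bessel coefficient* is $\mathcal B_B(E)=E[\mathfrak g^h_{\ge2},f]$, with $H=\mathrm{SO}(B)$. Superscripts and subscripts on $\mathfrak g$ indicate a grading element and its weights. For $\dim B\le1$ this is the Whittaker coefficient.

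**Lemma 5.1** (root exchange; see [GRS, §7.1]). *Let $\mathfrak r_1,\mathfrak r_2$ be $H$-stable ideals of the unipotent algebra $\mathfrak u=\mathfrak r_1+\mathfrak r_2$, with $[\mathfrak u,\mathfrak u]\subset\mathfrak c=\mathfrak r_1\cap\mathfrak r_2$. Suppose that $\varphi$ is an $H$-invariant character of each $\mathfrak r_i$, and that $\varphi([\,,])$ pairs $\mathfrak r_1/\mathfrak c$ and $\mathfrak r_2/\mathfrak c$ perfectly. Then $E[\mathfrak r_1,\varphi]=E[\mathfrak r_2,\varphi]$.*

*Proof.* Locally, Stone–von Neumann identifies the $\mathfrak c$-coinvariants with $\mathcal S(\mathfrak r_1/\mathfrak c)\otimes M$. The two further coinvariant maps are integration and evaluation at $0$.

Globally, Fourier expansion gives
$$e_{\mathfrak r_2,\varphi}(h)=\delta_{\mathfrak r_2/\mathfrak c}(h)\int_{(\mathfrak r_2/\mathfrak c)(\mathbb A)}e_{\mathfrak r_1,\varphi}(hu)\psi_\varphi(u)^{-1}du.$$
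By Dixmier–Malliavin, $e$ is a finite sum of convolutions along $R_1(\mathbb A)$. This inserts a Schwartz function of $u$, so the integral equals $e'_{\mathfrak r_1,\varphi}(h)$ for some $e'\in E$. The argument is symmetric in $\mathfrak r_1,\mathfrak r_2$. In both settings the normalizations absorb the moduli, because $\delta_{\mathfrak r_1/\mathfrak c}\delta_{\mathfrak r_2/\mathfrak c}=1$. ∎

For $f$ with $f^k=0$, define $D_f(u)=\sum_{i=0}^{k-1}f^iuf^{k-1-i}$ on $\mathrm{End}(U)$. Regard $U$ as an $F[z]/z^k$-module, with $z$ acting by $f$. Every module map $U\to F[z]/z^k\to U$ equals $D_f(u)$ for some $u$ of rank at most one, as in Higman's criterion. Hence the image of $D_f$ contains:

- every module map to or from a Jordan block of size $k$;
- the maps $f^j$, $j\ge1$, between Jordan blocks of size $k-1$.

We use smallness through the following observation.

> $(*)$ Fix a grading in which $f$ has weight $-2$ and $\varphi-f$ has weights $>-2$. Suppose $\varphi^k=y^k=0$, and $y-\varphi$ has weights $\ge-c$, where $c<2$. Then $y$ and $\varphi$ agree on the weight $c$ part of $\mathfrak g\cap\operatorname{im}D_f$.

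Indeed, the part of $y^k-\varphi^k$ of weight $-2(k-1)-c$ is $D_f((y-\varphi)_{-c})$, and $D_f$ is self-adjoint for the trace form.

Now let $s,Z\in\mathfrak g$ be commuting and diagonalizable with integer eigenvalues, those of $s$ being even. Let $[s,f]=-2f$ and $[Z,f]=0$. Let $\mathfrak m$ be a $Z$-stable subalgebra of the centralizer $\mathfrak g_f$, with $s$-weight $0$ and positive $Z$-weights. For $t\ge0$ put
$$\mathfrak r_t=\mathfrak g^{s+tZ}_{>1}+\mathfrak m .$$
This algebra changes only at the finitely many $t$ for which $\mathfrak w=\mathfrak g_1^{s+tZ}$ is non-zero. Write $\mathfrak w=\mathfrak w^+\oplus\mathfrak w^-$ according to the sign of the $Z$-weight. Just before and just after $t$, the algebra is $\mathfrak r_{t-}=\mathfrak r_t+\mathfrak w^-$ and $\mathfrak r_{t+}=\mathfrak r_t+\mathfrak w^+$. Put $\mathfrak z_t=\mathfrak g_f\cap\mathfrak w$.

**Lemma 5.2.** *Suppose that $\mathfrak z_t\subset\mathfrak w^+$, that $\varphi-f$ has $(s+tZ)$-weights $>-2$, and that $\varphi$ is a character of both $\mathfrak r_{t\pm}$.*

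*(i) We have $E[\mathfrak r_{t-}+\mathfrak z_t,\varphi]=E[\mathfrak r_{t+},\varphi]$.*

*(ii) If moreover $E$ is $k$-small, $\varphi^k=0$ and $\mathfrak z_t\subset\mathfrak m+\operatorname{im}D_f$, then*
$$E[\mathfrak r_{t-},\varphi]=\delta^{1/2}_{\mathfrak z_t/\mathfrak z_t\cap\mathfrak m}\,E[\mathfrak r_{t+},\varphi].$$

*Proof.* On $\mathfrak w$ the form $\varphi([\,,])$ equals $f([\,,])$. It pairs opposite $Z$-weights and has radical $\mathfrak z_t$. So Lemma 5.1 gives (i).

For (ii), expand along $\mathfrak z_t/\mathfrak z_t\cap\mathfrak m$. If $y^k=0$ and $y$ agrees with $\varphi$ on $\mathfrak r_{t-}$, then $y-\varphi$ has weights $\ge-1$. By $(*)$, $y$ also agrees with $\varphi$ on $\mathfrak z_t$. By smallness, only the mode $\varphi$ occurs. Now apply (i). ∎

If $s$ is neutral for $f$, then $\mathfrak g_f$ has non-positive $s$-weights, and $\mathfrak z_t\subset\mathfrak w^+$ holds automatically.

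The *centre* of a graded Jordan block is the average of its weights.

**Lemma 5.3.** *Let $E$ be $k$-small and $f^k=0$. Suppose $U=U'\oplus X\oplus X^*$ is stable under $s$ and $f$, and that $s$ is neutral on $U'$. Suppose that the isotropic space $X$ is a sum of $\ell$ blocks of size $k$ with distinct positive centres. Then, up to a modulus,*
$$E[\mathfrak g^s_{\ge2},f]=(\mathcal D_k^\ell E)[\mathfrak{so}(U')^s_{\geq2},f|_{U'}].$$

*Proof.* Let $Z$ act on each block by its centre, and take $\mathfrak m=0$. Then $s-Z$ is neutral, so $\mathfrak z_t\subset\mathfrak w^+$. A module map of non-zero $Z$-weight involves a block of size $k$, so $\mathfrak z_t\subset\operatorname{im}D_f$. Apply Lemma 5.2(ii) for all $t>0$. For large $t$, the pair $(\mathfrak r_t,f)$ defines the right side. ∎

**Lemma 5.4.** *Let $x\in B$ be isotropic and $B'=x^\perp/x$. The normalized constant term of $\mathcal B_B(E)$ along $x$ has the form $E[\mathfrak r,f]$. It has a Fourier expansion along a one-dimensional unipotent group, which commutes with $\mathrm{SO}(B')$ and has weight $1$ for $\mathrm{GL}(Fx)$. The zero mode is $\nu^{1/2}\mathcal B_{B'}(\mathcal D_1E)$, and each non-zero mode is $\mathcal B_{B'}(E)$.*

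*Proof.* Let $\dim C=2\ell+1$. Take $s=h$, let $Z$ be the grading defined by $x$, and let $\mathfrak m\subset\mathfrak{so}(B)$ be the corresponding nilradical. The part of $\mathfrak g_f$ of positive $Z$-weight is $\mathfrak m$ plus one line, which enters at $t=2\ell+1$. Expand along this line, and use Lemma 5.2(i) at all other times.

For the zero mode, continue to large $t$. A non-zero mode has $\varphi=f+f'$, where $f'$ sends $x$ to a non-zero highest weight vector of $C$. Then $\varphi$ is regular on $C\oplus\mathbb H$, with neutral element $h+(2\ell+2)Z$. Stop at $t=2\ell+2$. ∎

## 6. The kernel

Let $k\ge4$ be even and let $E$ be $k$-small. Let $J$ be the irreducible $\mathfrak{sl}_2$-module of dimension $k-1$, with its invariant form of Witt class $\langle1\rangle$. Suppose
$$U=(A\otimes J)\oplus B,\qquad \dim A=a,\quad\dim B=b,$$
and let $h,f$ act through $J$. The *kernel* is
$$\mathcal K_A(E)=E[\mathfrak g^h_{\ge2},f],\qquad H=\mathrm{SO}(A)\times\mathrm{SO}(B).$$
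We have
$$\mathfrak g_f=\mathfrak{so}(A)\oplus\mathfrak{so}(B)\oplus(A\otimes B)\oplus\mathfrak n.\tag{6.1}$$
Here $A\otimes B$ has $h$-weight $2-k$, and $\mathfrak n=\mathfrak g\cap\bigoplus_{j=1}^{k-2}\mathrm{End}(A)\otimes f^j$ lies in $\operatorname{im}D_f$.

**Proposition 6.1** (see-saw). *Let $A=A'\oplus A''$, with $A''$ split of dimension $2\ell+1\le k-1$. Let $C$ be Witt equivalent to $A''$ and of dimension $k-1-2\ell$. Then on $\mathrm{SO}(A')\times\mathrm{SO}(B)$,*
$$\mathcal B_{A'}\big(\mathcal K_A(E)\big)=\mathcal B_B\big(\mathcal K_{A'}(\mathcal D_k^\ell E)\big).$$
*The Bessel coefficients are taken in $\mathrm{SO}(A)$ and $\mathrm{SO}(B\oplus C)$ respectively.*

*Proof.* Let $x\in\mathfrak{so}(A'')$ be regular nilpotent with neutral element $Z$. Let $\mathfrak m=\mathfrak{so}(A)^Z_{>0}$.

*Construction of $\varphi$.* Since $x^k=0$, the matrix polynomial $P(z)=z^k(z-x)^{-1}=z^{k-1}+xz^{k-2}+\cdots$ is monic of degree $k-1$. Put $M=A''[z]/P(z)A''[z]$, with the symmetric form
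$$\langle u,v\rangle=\operatorname{Res}_{z=0}\ z^{-k}\big(u(-z),(z-x)v(z)\big).$$
Multiplication by $z$ is a skew operator $\varphi$ with $\varphi^k=0$. Give $z^iw$ the weight $k-2-2i+\mathrm{wt}_Z(w)$.

The filtration of $M$ by degree in $z$ is self-dual. After changing the sign of the form if necessary, its associated graded space is $A''\otimes J$, on which $\varphi$ induces $f$. Split the filtration compatibly with the form and the weights, and so identify $M$ with $A''\otimes J$. Then $\varphi$ has $(h+Z)$-weight $-2$, and $\varphi-f$ has $h$-weights $\ge0$. The diagonal blocks of $\varphi$ sum to $-x$, as they do for the companion matrix of $P$. Extend $\varphi$ by $f$ on $A'\otimes J\oplus B$. It restricts to a Bessel character on $\mathfrak m$.

The kernel of $z^{k-1}$ on the generating space $A''\subset M$ is $\ker x$. So $M$ has $2\ell$ blocks of size $k$, with centres $\pm1,\pm3,\dots,\pm(2\ell-1)$. It has one further block $C$, of size $k-1-2\ell$ and centre $0$.

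*Deformation.* Take $s=h$ and $0\le t<1$. Then $\varphi-f$ has $(h+tZ)$-weights $>-2$. We check that $\varphi$ is a character of $\mathfrak r_t$.

- It vanishes on brackets of elements of weight $>1$.
- It vanishes on $[\mathfrak m,\mathfrak m]$, which has $(h+Z)$-weights at least $4$.
- Suppose $\varphi([\mathfrak m,X])\ne0$, where $X$ has $(h,Z)$-weight $(p,q)$. Since $\mathfrak m$ centralizes $f$, we get $p\le0$ and $p+q\le0$. So $p+tq\le0$.

The space $A\otimes B$ has weights at most $2-k+2\ell\le0$. By (6.1), $\mathfrak z_t\subset\mathfrak m+\mathfrak n$. Lemma 5.2(ii) therefore identifies the left side with $E[\mathfrak g^{h+Z}_{\ge2},\varphi]$. By Lemma 5.3, this is the neutral coefficient of $\mathcal D_k^\ell E$ for the restriction of $\varphi$ to $A'\otimes J\oplus C\oplus B$.

Run the same deformation on that smaller space, now with $Z$ neutral for $\varphi|_C$ and $\mathfrak m=\mathfrak{so}(B\oplus C)^Z_{>0}$. The weights of $C$ are at most $k-2$, so the same verifications apply. They identify the right side with the same neutral coefficient. All moduli are trivial on $\mathrm{SO}(A')\times\mathrm{SO}(B)$. ∎

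**Proposition 6.2** (constant terms). *Let $A=X\oplus A'\oplus X^*$ with $X$ isotropic. The constant term of $\mathcal K_A(E)$ along $X$ has a Fourier expansion indexed by the linear maps $\eta:X\to B$ with isotropic image. Up to moduli, the modes are as follows.*

*(i) The mode $\eta=0$ is a Fourier coefficient of the constant term of $E$ along $X\otimes J$. If $\dim X=1$, it is $\mathcal K_{A'}(\mathcal D_{k-1}E)$.*

*(ii) A mode $\eta\ne0$ is invariant under the unipotent radical of the stabilizer of $Y=\eta(X)$ in $\mathrm{SO}(B)$. If $\dim X=1$, it is $\mathcal K_{A'}(\mathcal D_kE)$, with $B$ replaced by $Y^\perp/Y$.*

*Proof.* Take $s=h$. Let $Z$ act by $1,0,-1$ on $X,A',X^*$, and let $\mathfrak m=\mathfrak{so}(A)^Z_{>0}$. By (6.1), Lemma 5.2(ii) applies with $\varphi=f$ at every time except $t=k-1$, when $X\otimes B$ enters.

At that time, $(*)$ shows that the modes which occur are trivial on $\mathfrak z_t\cap\mathfrak n$. So they are $\varphi=f+f_\eta$. Here $f_\eta$ maps the lowest weight space of $X\otimes J$ to $B$ by $\eta$, and maps $B$ to the highest weight space of $X^*\otimes J$ by $-\eta^*$. For $\eta=0$, continue to large $t$. This gives (i).

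For $\eta\neq0$, $\varphi$ is a character of $\mathfrak r_t$ for $k-1\le t<k$, and $\mathfrak z_t=0$ for $k-1<t<k$. By Lemma 5.2(i), the mode is $E[\mathfrak g^{h+kZ}_{\ge2},\varphi]$, where $\varphi$ is now homogeneous of weight $-2$. By smallness it vanishes unless $\varphi^k=0$, which means that $\eta^*\eta=0$.

In that case, each vector of $Y$ is the last vector of a Jordan chain of length $k$, and $\varphi$ kills $Y^\perp\subset B$. So the nilradical $Y\wedge Y^\perp$ has weight $0$ and lies in $\operatorname{im}D_\varphi$. By $(*)$ with $c=0$, each of its one-parameter subgroups has only the trivial mode. This proves the invariance.

If $\dim X=1$, then $X\otimes J\oplus Y$ is a block of size $k$ and centre $k-1$, and Lemma 5.3 applies. ∎

Write $\mathrm{Sat}$ for the Satake multiset in the standard representation, viewed in the group ring of unramified characters. Put $\partial=\nu^{1/2}-\nu^{-1/2}$, which is not a zero divisor.

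**Proposition 6.3** (unramified correspondence). *Let $E$ be a string representation with bottoms $\beta_1,\dots,\beta_k$. Let $A$ be split, and let $B$ be split if $a$ is odd. If $\pi_A\otimes\pi_B$ is an irreducible spherical subquotient of $\mathcal K_A(E)$, then*
$$\partial\,\big(\mathrm{Sat}\,\pi_B-\omega\,\mathrm{Sat}\,\pi_A\big)=\sum_{i=1}^k\big(\beta_i^{-1}\nu^{(1-a)/2}-\beta_i\nu^{(a-1)/2}\big).\tag{6.2}$$

*Proof.* Call the right side $Q(\beta,a)$. We prove the identity, by induction on $N=\dim U$, for every unramified character occurring as a subquotient of the Jacquet module of $\mathcal K_A(E)$ along a Borel subgroup of $H$. For $a=0$ it follows from the definition of the bottoms.

Let $a=1$, so that $\mathcal K_A(E)=\mathcal B_B(E)$. If $b=1$, then $N=k$ and $E$ has a generic constituent. This forces all $c_i=1$ and $r_1=r_2=0$, and both sides vanish. If $b>1$, apply Lemma 5.4. The non-zero modes have a Jordan block of size $k+1$, so they vanish by smallness. By Lemma 4.1(i), the first exponent on $B$ is $\mu=\beta_i\nu^{1/2}$ for some $i$, and $\beta_i$ is replaced by $\beta_i\nu$. This decreases $Q$ by $\partial(\mu+\mu^{-1})$, as required.

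Let $a\ge2$, and apply Proposition 6.2 with $\dim X=1$. The Jacquet module has the mode $\eta=0$ as a quotient. The kernel of this quotient map is compactly induced from the modes $\eta\ne0$. Let $\mu_A$ be the exponent of $\mathrm{GL}(X)$. By Lemma 5.2, the modulus attached to a mode is the square root of the modulus on the sum of the spaces $\mathfrak z_t/\mathfrak z_t\cap\mathfrak m$ that were crossed.

*The mode $\eta=0$.* The crossed spaces are $k-2$ copies of $A'$ and one copy of $B$, all of weight $1$, and $(k-2)/2$ lines of weight $2$. Their total weight is $N-k-a+2$. By Lemma 4.1(i), all bottoms but one, say $\beta_i$, are multiplied by $\nu$. By (4.1),
$$\mu_A=\omega\beta_i^{-1}\nu^{-(N-k)/2}\,\nu^{(N-k-a+2)/2}=\omega\beta_i^{-1}\nu^{1-a/2}.$$
Hence $Q(\beta,a)-Q(\beta',a-2)=-\partial\,\omega(\mu_A+\mu_A^{-1})$, where $\beta'$ denotes the new bottoms. This is the required identity.

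*A mode $\eta\ne0$.* Let $\mathrm{GL}_1$ scale $X$ and $Y$ together. Before $t=k$ we cross $k/2-1$ copies of $A'$, the $(k-2)/2$ lines of weight $2$, and $X\otimes B$, which has total weight $b$. In Lemma 5.3 we cross $k/2$ copies of $A'$ and one copy of $Y^\perp/Y$. The total weight is
$$(k-1)(a-2)+(k-2)+2b-2=N-k+b-2.$$
All the bottoms are multiplied by $\nu$. By (4.1), this $\mathrm{GL}_1$ acts on each constituent by $\omega\nu^{(b-2)/2}$. The factor $\nu^{(b-2)/2}$ is the half-modulus of the stabilizer of $Y$. So, by the geometric lemma, the exponents on $B$ are Weyl conjugate to $\mu_B=\omega\mu_A^{-1}$ followed by the exponents on $Y^\perp/Y$. Neither side of (6.2) changes. ∎

## 7. Proofs of the theorems

Put $A_j=\langle1\rangle\oplus\mathbb H^j$. Let $V_j$ be the space of dimension $2j+1$ that is Witt equivalent to $W\oplus\langle-1\rangle$, if there is one.

**Theorem 7.1.** *Suppose $L^S(\frac12,\Pi\times\tau)\ne0$. Let $\sigma$ be cuspidal on $\mathrm{SO}(W)$, with parameter $\tau$ and label $\chi_{\Pi_v}$ at every $v$. If every $\tau_i$ has even degree, assume that $\sigma$ is orthogonal to $\sigma^\theta$. Then $V_n$ exists, and $\mathrm{SO}(V_n)$ has a cuspidal $\pi'$ with parameter $\Pi$ and $\mathcal P(\pi',\sigma)\ne0$.*

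*Proof.* **Step 0: choices.** Take $\pi^\flat$ on $\mathrm{SO}(V_m)$ from Lemma 3.3, and let $\Pi^\flat$ be its parameter. By (L),
$$\chi_{\Pi_v^\flat}=\chi_{\Pi_v}\quad\text{on the component group of }\tau_v\text{ for }\mathrm{SO}(W).\tag{7.1}$$
Take an even $d>n$ and a unitary cuspidal $\rho_0$ on $\mathrm{GL}_d$ unramified outside $S$. One exists by the standard globalization of a supercuspidal representation at a dyadic place. Put $k=2m+2d$ and $r=k/2+m-1$.

Choose $\rho=\rho_0\nu^{it}$, not self-dual, so that Proposition 4.2 holds, $L^S(\frac12,\Pi\times\rho)\ne0$, and $\mathcal P(E_0,\pi^\flat)\ne0$. By (Z1), these conditions exclude only countably many $t$.

With $A=\mathbb H^{r+1}$ we have
$$U_r=(A\otimes J)\oplus W,\qquad U_j=(A_j\otimes J)\oplus V_j .$$
Let $\mathcal K$ and $\mathcal K_j$ be $\mathcal K_A(E_r)$ and $\mathcal K_{A_j}(E_j)$, multiplied by $\omega$ of the spinor norm of the first variable. Put $\mathcal K_j=0$ if $V_j$ does not exist. Replacing $E_j$ by $E_j^\theta$ does not change $\mathcal K_j$, since $\theta$ can be taken to be $-1$ on $V_j$.

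Integration against $\mathcal K_j$ lifts cusp forms in both directions between $\mathrm{SO}(A_j)$ and $\mathrm{SO}(V_j)$. Denote both lifts by $\Theta_j$. For the bottoms $T_v\nu^{-j}$ and $a=2j+1$, the right side of (6.2) is zero. By Lemma 3.2(a), $\Theta_j$ takes a cuspidal representation with generic parameter to a sum of cuspidal representations with the same parameter. By multiplicity one,
$$\bar\pi'\subset\Theta_j(\pi)\iff\bar\pi\subset\Theta_j(\pi').\tag{7.2}$$

Proposition 6.1 gives two identities.

- **(W)** Let $2j+1\le k-1$ and let $\pi'$ be cuspidal on $\mathrm{SO}(V_j)$. Then $\Theta_j(\pi')$ has a non-zero Whittaker coefficient if and only if $\mathcal P(E_0,\pi')\neq0$. This applies to $j=m$ and to $j=n$.
- **(S)** For $m\le j\le r$, we have $\mathcal B_{A_j}(\mathcal K)=\mathcal B_W(\mathcal K_j)$ on $\mathrm{SO}(A_j)\times\mathrm{SO}(W)$.

**Step 1: the lift of $\bar\sigma$ consists of Eisenstein series.** Let $\mathcal T$ be the lift of $\bar\sigma$ to $\mathrm{SO}(A)$ by $\mathcal K$, and put $\delta=\tau\boxplus\rho$. Here $a=2r+2$, so the right side of (6.2) is $-\partial T_v$. Thus $\mathcal T$ has the Satake parameters of $\tau\boxplus T=\delta\boxplus\delta^\vee$.

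Apply Proposition 6.2 to any isotropic $X\subset A$. The modes $\eta\ne0$ integrate to zero against $\bar\sigma$, by unfolding and cuspidality. So the constant terms of $\mathcal T$ come from those of $E_r$, and $\mathcal T$ has no logarithms. Hence Lemma 3.2(b) applies.

If some $\tau_i$ has odd degree, then $\mathrm{Eis}_X(\delta)=\mathrm{Eis}_{\theta X}(\delta)$ for a Lagrangian $X$. Suppose that all degrees are even. The subspaces $X\otimes J$ and $\theta X\otimes J$ are exchanged by an element of $\mathrm{SO}(U_r)(F)$. As $\dim J$ is odd, this element has determinant $-1$ on $W$. By Proposition 4.2(4), one of the two constant terms of $E_r$ lies in $\sigma^\theta$ on $\mathrm{SO}(W)$. It therefore pairs to zero with $\bar\sigma$.

In both cases, $\mathcal T\subset\mathrm{Eis}_X(\delta)$ for a single Lagrangian $X$. By (C2), $\mathrm{Eis}_X(\delta)$ is a multiplicity-free sum of irreducible representations, and $\mathcal T$ is the sum of some of them.

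**Step 2: $\mathcal T$ has a non-zero period.** By (W), $\Theta_m(\pi^\flat)\neq0$. Let $\bar\pi_1$ be an irreducible summand. By (7.2), $\Theta_m(\pi_1)$ contains $\bar\pi^\flat$, so it has a non-zero period against $\bar\sigma$. By (S), some irreducible $\Sigma\subset\mathcal T$ satisfies $\mathcal P(\Sigma,\pi_1)\neq0$. The parameter of $\pi_1$ is $\Pi^\flat$.

**Step 3: the central value.** Take $\pi_0$ on $\mathrm{SO}(A_n)$ from (G). The function $L^S(s,\delta,\Lambda^2)$ is holomorphic at $s=1$, because the $\tau_i$ are distinct and orthogonal and $\rho$ is not self-dual. Also $L^S(\frac12,\Pi\times\delta)\neq0$. By (Z2), some irreducible $\Sigma'\subset\mathrm{Eis}_X(\delta)$ satisfies $\mathcal P(\Sigma',\pi_0)\ne0$.

We may assume that no $\rho_v$ has a self-dual summand in its parameter, since this again excludes only countably many $t$. Then $\delta_v\oplus\delta_v^\vee$ and $\tau_v$ have the same component group. By (L), the labels of $\Sigma_v$ and $\Sigma'_v$ are $\chi_{\Pi^\flat_v}$ and $\chi_{\Pi_v}$. These agree by (7.1). So $\Sigma=\Sigma'$ by (C2), and
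$$\Sigma\subset\mathcal T,\qquad\mathcal P(\Sigma,\pi_0)\ne0.\tag{7.3}$$

**Step 4: $\Theta_n(\pi_0)\ne0$.** Call a complex measure *rapidly decreasing* if it integrates absolutely every function of moderate growth. We claim:

> $(\dagger_j)$ A rapidly decreasing measure on $[\mathrm{SO}(A_j)]$ that annihilates $\kappa(\cdot,h)$ for all $\kappa\in\mathcal K_j$ and all $h$ also annihilates $\mathcal B_{A_j}(\Sigma)$.

For $m\le j\le r$, this follows from (S) and $\Sigma\subset\mathcal T$. We show that $(\dagger_j)$ implies $(\dagger_{j-1})$.

Let $\alpha$ be a rapidly decreasing measure annihilating $\mathcal K_{j-1}$. For a function $\xi$ on $[\mathrm{SO}(A_j)]$, let $\xi_N$ be its constant term along an isotropic line, and put
$$c_\xi(u)=\int\xi_N(ug)\,d\alpha(g),\qquad u\in F^\times\backslash\mathbb A^\times.$$
For $\xi=\kappa(\cdot,h)$, Proposition 6.2(ii) shows that $\alpha$ kills every mode $\eta\ne0$. By Proposition 6.2(i), $c_\xi$ then lies in a finite-dimensional translation-invariant space $\mathcal Q$, independent of $\kappa$ and $h$.

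Integrating $c_\xi$ against a compactly supported measure that kills $\mathcal Q$ defines a rapidly decreasing measure annihilating $\mathcal K_j$. By $(\dagger_j)$, it follows that $c_\xi\in\mathcal Q$ for all $\xi\in\mathcal B_{A_j}(\Sigma)$.

Now expand $c_\xi$ by Lemma 5.4. The zero mode comes from a constant term of $\Sigma$, so it is finite under translation in $u$. The sum of the non-zero modes is therefore also finite under translation. By uniform moderate growth, this sum is rapidly decreasing as $|u|\to\infty$. Hence it vanishes.

This holds for every vector of $\Sigma$. Translating by the one-dimensional unipotent group of Lemma 5.4, we see that $\alpha$ kills each non-zero mode separately. These modes form $\mathcal B_{A_{j-1}}(\Sigma)$, which proves the claim.

Apply $(\dagger_n)$ to the measures $\xi_0(g)\,dg$, $\xi_0\in\pi_0$. By (7.3), $V_n$ exists and $\Theta_n(\pi_0)\neq0$.

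**Step 5: conclusion.** Let $\bar\pi'$ be an irreducible summand of $\Theta_n(\pi_0)$. Then $\pi'$ is cuspidal with parameter $\Pi$. By (7.2), $\Theta_n(\pi')$ contains the globally generic representation $\bar\pi_0$. By (W), $\mathcal P(E_0,\pi')\ne0$. Since $E_0=\mathrm{Eis}(\rho\otimes\sigma)$, (Z1) gives $\mathcal P(\pi',\sigma)\ne0$. ∎

**Proof of Theorem A.** By (L), $\sigma_v$ has label $\chi_{\Pi_v}$. We first arrange the orthogonality hypothesis of Theorem 7.1. It is automatic unless every $\tau_i$ has even degree and $\sigma\cong\sigma^\theta$.

In that case, extend $\sigma$ to $\mathrm O(W)(\mathbb A)$ in two ways that differ by $\det$ at one place. Both extensions are automorphic by (C1). Restriction of functions gives two embeddings $\iota_\pm$ of $\sigma$, which we scale to be isometric. They satisfy $(\iota_\pm\xi)^\theta=\pm\iota_\pm(I\xi)$ for one unitary operator $I$. So their images are orthogonal, and $\sigma'=(\iota_++\iota_-)\sigma$ is orthogonal to $\sigma'^\theta=(\iota_+-\iota_-)\sigma$. In all other cases put $\sigma'=\sigma$.

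Theorem 7.1 gives $\pi'$ on $\mathrm{SO}(V_n)=\mathrm{SO}(V)$ with $\mathcal P(\pi',\sigma')\ne0$. By (L), $\pi'_v\cong\pi_v$ for all $v$. By multiplicity one, $\pi'=\pi$. ∎

**Proof of Theorem B.** The functions $L(s,\Pi\times\tau_i)$ and the inverses of their local factors are entire. So the hypothesis gives $L(\frac12,\Pi\times\tau_i)\neq0$, and hence $\varepsilon(\frac12,\Pi\times\tau_i)=1$, for every $i$. Thus $\prod_v\chi_{\Pi_v}$ is trivial on the global component group of $\tau$.

In particular, the local quadratic spaces determined by the labels $\chi_{\Pi_v}$ come from a global space $W$. By (C1), there is a discrete $\sigma$ on $\mathrm{SO}(W)$ with these labels. It is cuspidal, since $\tau$ has no summand of the form $\varrho\boxplus\varrho^\vee$. Choose its realization as in the preceding proof, and apply Theorem 7.1. ∎
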